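\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{times}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{construction}{Construction}

\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title{Local Computation Needs $\widetilde\Omega(\Delta^{5/2})$ Probes for Maximal Independent Set\\ and $\widetilde\Omega(\Delta^{2})$ Probes for Maximal Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}
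\maketitle

\begin{abstract}
A local computation algorithm (LCA) answers questions about one fixed solution to a problem while reading only a small part of the input. For maximal independent set (MIS) on $n$-vertex graphs of maximum degree $\Delta$, Reingold and Vardi gave an LCA that makes $2^{O(\Delta)}\polylog n$ probes. Ghaffari (2022) reduced this to $\poly(\Delta)\log n$, and asked whether the dependence on $\Delta$ can be made linear or quadratic. We show that it can be neither.

We prove three results: (1) every LCA for MIS needs $\Omega(\Delta^{5/2}/\log^3\Delta)$ adjacency-list probes; (2) every LCA for MIS or for maximal matching needs $\Omega(\Delta^2/\log^3\Delta)$ probes, even if each probe returns an entire neighborhood; and (3) these bounds survive a small number of wrong answers, and in that setting the bound for maximal matching is tight up to polylogarithmic factors. The bounds hold for adaptive algorithms with unlimited time, space and shared randomness, and for every $n\ge\Delta^{40}$. To our knowledge, no superlinear lower bound in $\Delta$ was known for general LCAs for either problem.
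\end{abstract}

\section{Introduction}

Suppose that we want a maximal independent set in a graph that is too large to read, and that we only ever need to know about one vertex at a time. A \emph{local computation algorithm} (LCA), as defined by Rubinfeld, Tamir, Vardi and Xie \cite{RTVX11} and Alon, Rubinfeld, Vardi and Xie \cite{ARVX12}, receives such an inquiry,\footnote{As in \cite{RV16}, an \emph{inquiry} is a question put to the algorithm. An access that the algorithm makes to the graph is a \emph{probe}.} probes the graph in a few places, and replies. Different inquiries share a random seed and nothing else, yet the replies must all describe the same solution. MIS and maximal matching are the benchmark problems of this model, and most of the work on them concerns the way the number of probes grows with the maximum degree $\Delta$.

Reingold and Vardi \cite{RV16} obtained $2^{O(\Delta)}\polylog n$ probes for both problems by simulating an online algorithm on a pseudorandom order. They showed that their simulation is inherently exponential in the degree, and left open what other algorithms can do. After a series of improvements \cite{LRY17,Gha16,GU19}, Ghaffari \cite{Gha22} reached $\poly(\Delta)\log n$ probes. The exponent of his polynomial is large, and he asked whether a ``linear or quadratic'' dependence on $\Delta$ is possible. A linear bound is a natural target. It is achievable for constant-factor approximate matching \cite{KMNT20}, and the recursive greedy algorithm for MIS makes only $O(\Delta)$ calls from an average vertex \cite{YYI09}.

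In this work we rule out both the linear and the quadratic dependence. The proof uses a property of algorithms with few probes: their acceptance probability is a very smooth function of the input distribution. We construct a family of distributions on which no correct algorithm can be that smooth.

\subsection{Our Contributions}

We consider the two kinds of probes of Feige, Patt-Shamir and Vardi \cite{FPV18}. A \emph{weak probe} returns one entry of an adjacency list; this is the model in which Ghaffari asked his question. A \emph{strong probe} returns a whole list. Our main result (Theorem~\ref{thm:main}) is the following. For all sufficiently large $\Delta$ and all $n\ge\Delta^{40}$:
\begin{enumerate}
\item Every LCA for MIS needs $\Omega(\Delta^{5/2}/\log^3\Delta)$ weak probes.
\item Every LCA for MIS, and every LCA for maximal matching, needs $\Omega(\Delta^{2}/\log^3\Delta)$ strong probes. For maximal matching this holds on bipartite graphs.
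\end{enumerate}
Since $n$ may be polynomial in $\Delta$, an extra factor of $\polylog n$ does not help. The second bound separates maximal matching from constant-factor approximate matching, which needs only $O(\Delta\log n)$ weak probes \cite{KMNT20}. The greedy algorithms for our two problems are neighborhood-dependent in the sense of \cite{RV16}, so the bounds also apply to every method of converting such online algorithms to LCAs.

Both bounds hold for \emph{tolerant} LCAs, which may err on a few inquiries. For tolerant maximal matching, a theorem of Behnezhad \cite{Beh21} gives $O(\Delta^2\log n)$ strong probes, so there the exponent $2$ is exact. We do not determine whether the exponent $5/2$ is optimal.

The idea is easiest to see for matching. Take a random bipartite graph whose vertices have degree $s$ or $2s$, where $s=\Theta(\Delta)$. Bias the choice between the two degrees by $+\eps$ on the left and by $-\eps$ on the right, so that the sides have about $(3+\eps)N/2$ and $(3-\eps)N/2$ vertices. By expansion, \emph{every} maximal matching covers all but an $O(\log s/s)$ fraction of the smaller side. Its size is therefore $(3-|\eps|)N/2$, up to an error of $O(N\log s/s)$. As a function of $\eps$, this has a corner at $0$. On the other hand, a strong probe reveals only the outcome of one $\eps$-biased coin. The acceptance probability of a procedure that tosses $Q$ such coins is close to a polynomial of logarithmic degree on an interval of length about $1/\sqrt Q$. By Bernstein's theorem on approximating $|x|$, it can follow the corner only if $Q=\widetilde\Omega(s^2)$.

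For MIS we can also hide the coins. We use two regular graphs with the same size and degree: a blow-up of four triangles and a blow-up of three squares. All maximal independent sets of the first have size $4$, and all those of the second have size $6$. Weak probes cannot tell the two apart before some vertex is met twice, which takes about $\sqrt s$ probes. Each coin now costs $\sqrt s$ probes, and the exponent becomes $5/2$.

\subsection{Related Work}

The construction of Parnas and Ron \cite{PR07} gives a lower bound of $\Omega(\Delta)$ weak probes for constant-factor approximate matching, and hence for maximal matching. As noted in \cite{BRR23b}, that approach cannot give a superlinear bound. Feige, Patt-Shamir and Vardi \cite{FPV18} showed that maximal matching needs $n^{1/2-o(1)}$ strong probes when the degree is unrestricted. Lower bounds on distributed round complexity \cite{KMW16,BBHORS21} are at most linear in $\Delta$, as both problems can be solved in $O(\Delta+\log^*n)$ rounds.

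Superlinear bounds were known for harder problems and for restricted algorithms. Behnezhad, Roghani and Rubinstein proved a bound of $\Delta^{1.2-o(1)}$ for approximating maximum matching within a factor better than $2/3$ \cite{BRR23a}, and of $\Delta^{\Omega(1/\gamma)}$ for additive error $\gamma n$ \cite{BRR23b}. These do not apply to a maximal matching, which in general is only a $1/2$-approximation. Azarmehr, Behnezhad, Ghafari and Sudan \cite{ABGS25} proved a superpolynomial bound for \emph{non-adaptive} LCAs. Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos \cite{KMNT20} showed that one particular algorithm, the recursive greedy procedure of Nguyen and Onak \cite{NO08}, can make $\Omega(\Delta^{2-\gamma})$ calls in expectation, for every constant $\gamma>0$. A polynomial upper bound for that procedure on trees appears in \cite{DMMR26}.

Several of our ingredients have precedents. That maximal matchings in random regular graphs are nearly perfect is standard, and is used for distributed lower bounds in \cite{KS25,BDO26}. Treating an acceptance probability as a polynomial is the polynomial method \cite{BBCMW01}. Polynomial approximation of $|x|$ is used in statistics to bound the accuracy of estimating nonsmooth functionals \cite{LNS99,CL11}. Padding the input to make remote probes useless is an idea of G\"o\"os, Hirvonen, Levi, Medina and Suomela \cite{GHLMS16}. Birthday arguments for graph exploration go back to Goldreich and Ron \cite{GR02}.

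\subsection{Paper Organization}

Section~\ref{sec:prelim} defines the model and proves that a procedure with few coins cannot follow a corner. Section~\ref{sec:cores} describes the hard graphs and determines the size of all their solutions. Section~\ref{sec:local} removes remote probes and fixes the seed. Section~\ref{sec:main} turns an LCA into a coin-tossing procedure and proves the main theorem. Section~\ref{sec:tight} discusses tightness. A routine coupling is deferred to Appendix~\ref{app:coupling}.

\section{Preliminaries}
\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $B(n,p)$ for the binomial distribution. Throughout, $\Delta$ is larger than a suitable absolute constant, and
\[
s=\lfloor\Delta/6\rfloor,\qquad \delta=\frac{4\ln s}{s},\qquad k=\lceil2\log_2s\rceil,\qquad N=s^{11}.
\]
Note that $\delta\ge1/s$ and $k+2\le\delta s$. A \emph{solution} is a maximal matching or a maximal independent set, according to the problem under discussion.

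\subsection{Local Computation Algorithms}

The input is a simple graph of maximum degree at most $\Delta$, whose vertices are named by $[n]$. Each vertex has a list of its neighbors, in an arbitrary order. A \emph{weak probe} $(v,i)$ returns the degree of $v$ and the $i$th entry of its list, if there is one. A \emph{strong probe} $v$ returns the whole list. Any name in $[n]$ may be probed. An inquiry is a vertex (for MIS) or an edge (for matching), and asks whether it belongs to the solution.

\begin{definition}[LCA, tolerant LCA]
A \emph{$q$-probe LCA} is an algorithm that knows $n$ and $\Delta$, reads a random seed of unbounded length that is common to all inquiries, and keeps no other state. For every input, with probability at least $2/3$ over the seed, there must be a solution $S$ such that every inquiry is answered according to $S$ within $q$ probes.

Let $m$ be the number of non-isolated vertices of the input. A \emph{tolerant} $q$-probe LCA is defined in the same way, except that it may answer wrongly, or exceed $q$ probes, on up to $m/\Delta^2$ non-isolated vertices (for MIS) or up to $m/\Delta$ edges (for matching). Its answers on isolated vertices are ignored.
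\end{definition}

\begin{rem}
In \cite{RV16,Gha22} the answers are always consistent, and each inquiry may exceed its budget with small probability. If that probability is at most $1/(3\Delta^2)$, Markov's inequality shows that the algorithm is a tolerant LCA in our sense. Our bounds therefore cover these definitions too.
\end{rem}

\subsection{Approximating the Absolute Value}

\begin{fact}[Bernstein \cite{Ber14}]\label{fact:bernstein}
There is a constant $\beta>0$ such that for every $j\ge1$, every real polynomial $p$ of degree at most $j$ satisfies $\max_{x\in[-1,1]}\bigl|p(x)-|x|\bigr|\ge\beta/j$.
\end{fact}

By Chebyshev's alternation theorem, the best approximation to $|x|$ of degree at most $k$ attains its maximum error, with alternating signs, on a set $X\subset[-1,1]$ of $k+2$ points. No polynomial of degree at most $k$ has smaller error at all of these points, since the difference between the two polynomials would change sign $k+1$ times. Thus every real polynomial $p$ of degree at most $k$ satisfies
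\begin{equation}\label{eq:bernstein}
\max_{x\in X}\bigl|p(x)-|x|\bigr|\ge\beta/k.
\end{equation}
We set
\[
r=44k\delta/\beta=O(\log^2s/s),\qquad \E=\{rx:x\in X\}.
\]

\subsection{Coin Procedures}

\begin{definition}[Coin procedure]
Let $\eps\in[-1/2,1/2]$ be unknown. A \emph{left coin} shows $1$ with probability $(1+\eps)/2$, and a \emph{right coin} shows $1$ with probability $(1-\eps)/2$. A \emph{$Q$-coin procedure} is a randomized procedure that adaptively tosses at most $Q$ independent left or right coins, and then accepts or rejects. It has no other access to $\eps$. We denote its acceptance probability by $P(\eps)$.
\end{definition}

\begin{lemma}\label{lem:smooth}
$P$ is a real polynomial, and $|P(x+iy)|\le e^{2Qy^2}$ for all real $x,y$ with $|x|\le1/2$.
\end{lemma}

\begin{proof}
Once its private randomness is fixed, the procedure is a decision tree of depth at most $Q$. Summing over the accepting leaves and averaging gives
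\[
P(z)=\sum_{a+a'\le Q}w_{a,a'}(1+z)^a(1-z)^{a'},\qquad w_{a,a'}\ge0.
\]
Let $z=x+iy$. Since $1\pm x\ge1/2$, we have $|1\pm z|^2=(1\pm x)^2+y^2\le(1\pm x)^2(1+4y^2)$. Hence $|P(z)|\le(1+4y^2)^{Q/2}P(x)\le e^{2Qy^2}$, as $P(x)$ is a probability.
\end{proof}

\begin{proposition}\label{prop:corner}
Let $f(\eps)=\alpha-\lambda|\eps|$ with $\lambda\ge1/2$, and let $0<b\le12$. If a $Q$-coin procedure satisfies $|bs\,P(\eps)-f(\eps)|\le20\delta$ for all $\eps\in\E$, then $Q=\Omega(s^2/\log^3s)$.
\end{proposition}

\begin{proof}
Suppose that $32Qr^2\le\ln s$, and let $F=bs\,P$. As $4r\le1/2$, Lemma~\ref{lem:smooth} gives $|F(z)|\le12s\,e^{32Qr^2}\le12s^2$ on the circle $|z|=4r$. By Cauchy's estimate, the coefficient of $z^j$ in $F$ is at most $12s^2(4r)^{-j}$ in absolute value. Let $p$ consist of the terms of $F$ of degree at most $k$. For $|\eps|\le r$,
\[
|F(\eps)-p(\eps)|\le12s^2\sum_{j>k}4^{-j}=4s^2\,4^{-k}\le4s^{-2}\le\delta.
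\]
So $|p-f|\le21\delta$ on $\E$. However, applying \eqref{eq:bernstein} to the polynomial $x\mapsto(\alpha-p(rx))/(\lambda r)$ gives
\[
\max_{\eps\in\E}|p(\eps)-f(\eps)|\ge\lambda r\beta/k\ge22\delta,
\]
a contradiction. Therefore $Q>\ln s/(32r^2)=\Omega(s^2/\log^3s)$.
\end{proof}

\section{Solutions in Random Block Graphs}
\label{sec:cores}

The hard graphs for the two problems, which we call \emph{cores}, are built on a common skeleton. We take $b=2$ for matching and $b=12$ for MIS.

\begin{definition}[Skeleton]
The \emph{skeleton with bias $\eps$} has $N$ left \emph{blocks} and $N$ right blocks. A block consists of $b$ \emph{bags}, and a bag consists of $s$ \emph{slots}. A uniformly random bijection pairs the left slots with the right slots, and the $bsN$ pairs are called \emph{links}. Independently, each block receives a \emph{type} in $\{0,1\}$, by a left coin for a left block and a right coin for a right block.
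\end{definition}

\begin{construction}[Matching core]\label{con:mm}
A block of type $0$ is a single vertex, which owns the slots of both bags. A block of type $1$ consists of two vertices, one for each bag. Each link is an edge between the owners of its slots. If several links join the same two vertices, we keep one and \emph{discard} the others. Each vertex lists its neighbors according to a uniformly random ordering of its slots. The \emph{capacity} of a block is its number of vertices: $1$ for type $0$, and $2$ for type $1$.
\end{construction}

\begin{construction}[MIS core]\label{con:mis}
The twelve bags of a block are arranged in four disjoint triangles if its type is $0$, and in three disjoint squares ($4$-cycles) if its type is $1$. Two distinct slots of a block are \emph{adjacent} if they lie in the same bag, or in consecutive bags of a cycle. For both types, every slot is adjacent to exactly $d=3s-1$ slots. Each slot chooses an independent, uniformly random ordering of the slots adjacent to it.

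The vertices of the core are the links. Two links are neighbors if their left slots are adjacent or their right slots are adjacent. The list of a link is given by the ordering of its left slot, followed by the ordering of its right slot, with repeated entries deleted. A triangle has \emph{capacity} $1$ and a square has capacity $2$, so a block has capacity $4$ for type $0$ and $6$ for type $1$.
\end{construction}

Both cores have maximum degree at most $6s\le\Delta$, and the matching core is bipartite. In both, a solution is a set of links. Let $c_L$ and $c_R$ be the total capacities of the two sides, and define
\[
f(\eps)=\begin{cases}\frac32-\frac12|\eps|&\text{for matching,}\\[2pt] 5-|\eps|&\text{for MIS.}\end{cases}
\]
The smaller of the expectations of $c_L$ and $c_R$ is exactly $f(\eps)N$.

\subsection{Bounding the Size of a Solution}

Let $h=\lceil\delta bN\rceil$. A \emph{hole} consists of $h$ left bags and $h$ right bags with no link between them.

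\begin{lemma}\label{lem:hole}
The skeleton has a hole with probability at most $s^{-2h}$.
\end{lemma}

\begin{proof}
Fix $h$ bags on each side, and expose the partners of the $hs$ chosen left slots one at a time. The probability that they all avoid the chosen right bags is at most $(1-h/(bN))^{hs}\le e^{-\delta hs}=s^{-4h}$. The number of ways to choose the bags is $\binom{bN}{h}^2\le(e/\delta)^{2h}\le s^{2h}$.
\end{proof}

\begin{lemma}\label{lem:rigid}
If there is no hole, every solution $S$ of the core satisfies $\min(c_L,c_R)-h<|S|\le\min(c_L,c_R)$.
\end{lemma}

\begin{proof}
For matching, the upper bound is clear. If $|S|\le\min(c_L,c_R)-h$, each side has at least $h$ unmatched vertices, which own at least $h$ bags. Some link joins these two sets of bags. Two unmatched vertices are therefore adjacent, contradicting maximality.

For MIS, call a slot \emph{used} if its link is in $S$. Each side has exactly $|S|$ used slots, and no two are adjacent. So a triangle contains at most one used slot and a square at most two, which gives the upper bound.

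Call a bag \emph{free} if neither it nor the two bags next to it contain a used slot. In a cycle with no used slot, all bags are free. In a square with exactly one used slot, the opposite bag is free. Thus a cycle that falls short of its capacity by $j$ has at least $j$ free bags. If $|S|\le\min(c_L,c_R)-h$, each side has at least $h$ free bags, so some link joins two free bags. This link is not in $S$ and has no neighbor in $S$, contradicting maximality.
\end{proof}

\begin{corollary}\label{cor:size}
With probability at least $1-s^{-9}$, every solution $S$ of the core with bias $\eps$ satisfies $\bigl||S|/N-f(\eps)\bigr|\le15\delta$.
\end{corollary}

\begin{proof}
By Chebyshev's inequality, the number of blocks of type $1$ is within $\delta N$ of its expectation on both sides, except with probability $1/(2\delta^2N)\le s^{-9}/2$. In that case $\min(c_L,c_R)$ is within $2\delta N$ of $f(\eps)N$. Now apply Lemmas~\ref{lem:hole} and~\ref{lem:rigid}, noting that $s^{-2h}\le s^{-9}/2$ and $h\le13\delta N$.
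\end{proof}

\section{Local Runs with a Fixed Seed}
\label{sec:local}

From now on, $n\ge\Delta^{40}$, and $\mathcal A$ is a tolerant $q$-probe LCA for one of the two problems, with $q\le s^3$. We may assume that $\mathcal A$ stops and answers ``no'' whenever it would exceed $q$ probes.

\begin{definition}[Local run]
Fix a seed $\rho$ and a graph whose vertices carry names from $[n]$, not necessarily distinct. The \emph{local run} on an inquiry executes $\mathcal A$ with seed $\rho$ as follows. A vertex is \emph{seen} if it is part of the inquiry or has been returned by a probe. When $\mathcal A$ probes a name that belongs to a seen vertex, the probe is applied to the first seen vertex with that name. Any other probe is \emph{remote}, and is answered as if the name belonged to an isolated vertex. The run \emph{accepts} if $\mathcal A$ answers ``yes''.
\end{definition}

Give the vertices of a core with bias $\eps$ independent uniform names from $[n]$. Let $p_\rho(\eps)$ be the probability that the local run accepts a uniformly random link, where a discarded link counts as a rejection. The next lemma shows that a single seed follows the corner of $f$ on all of $\E$.

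\begin{lemma}\label{lem:seed}
There is a seed $\rho$ such that $|bs\,p_\rho(\eps)-f(\eps)|\le17\delta$ for all $\eps\in\E$.
\end{lemma}

\begin{proof}
Let $T=s^5$. Take $T$ independent cores with bias $\eps$ for each $\eps\in\E$, with independent uniform names, and draw a seed $\rho$ independently. There are $(k+2)T\le s^6$ cores. Their total number of vertices, and their total number of links, are both at most $n_0=12s^{18}$. If the names are distinct, let $G$ be the graph on $[n]$ formed by the cores, with every unused name an isolated vertex. Consider the following events.

\begin{enumerate}[label=(\alph*)]
\item \emph{The names are distinct, and no remote probe, in the local run on any link, is to the name of a vertex of a core.} Condition on the seed, the unnamed cores, and the history of one run up to a remote probe. The names of the unseen vertices are still uniform, so the probe hits one with probability at most $n_0/n$. Hence this event fails with probability at most $(q+1)n_0^2/n=O(s^{39}/n)=o(1)$.

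\item \emph{Every core satisfies the conclusion of Corollary~\ref{cor:size}.} This fails with probability at most $s^{-3}$.

\item \emph{For each $\eps\in\E$, the number $Y_\eps$ of links accepted by local runs in the cores with bias $\eps$ satisfies $|Y_\eps/(NT)-bs\,p_\rho(\eps)|\le\delta$.} A local run depends only on $\rho$ and on its own named core. Given $\rho$, the quantity $Y_\eps/(NT)$ is therefore an average of $T$ independent variables in $[0,12s]$, each with mean $bs\,p_\rho(\eps)$. By Chebyshev's inequality, this event fails with probability at most $(k+2)\cdot144s^2/(T\delta^2)=o(1)$.

\item \emph{The names are distinct, and $\mathcal A$ with seed $\rho$ succeeds on $G$.} Since $G$ is independent of $\rho$, this has probability at least $2/3-o(1)$.
\end{enumerate}

Fix an outcome in which all four events hold. By (a), the local runs coincide with the executions of $\mathcal A$ on $G$. By (d), they agree with some solution $S$ of $G$, apart from the tolerated exceptions. The number of exceptions is at most
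\[
\frac{4NT(k+2)}{\Delta}\quad\text{for matching,}\qquad\qquad\frac{12sNT(k+2)}{\Delta^2}\quad\text{for MIS.}
\]
Both are at most $\delta NT$, because $\Delta\ge6s$ and $k+2\le\delta s$. The restriction of $S$ to a core is a solution of that core, so (b) gives $|Y_\eps/(NT)-f(\eps)|\le16\delta$. The lemma now follows from (c).
\end{proof}

\section{From LCA to Coin Procedure}
\label{sec:main}

Fix the seed $\rho$ of Lemma~\ref{lem:seed}. We show that $p_\rho$ is close to the acceptance probability of a procedure with few coins. The first step is to unfold the core into a tree of blocks.

\begin{definition}[Tree instance]
Start with a \emph{root link}, which joins a uniformly random slot of a new left block to a uniformly random slot of a new right block. Link every slot that is not yet linked to a uniformly random slot of a new block on the other side, and continue forever. The first slot of a block to be linked is its \emph{entry slot}. Types, orderings and names are drawn independently as before, and the graph is defined by Construction~\ref{con:mm} or~\ref{con:mis}. We denote by $p^*(\eps)$ the probability that the local run accepts the root link.
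\end{definition}

We prove the following in Appendix~\ref{app:coupling}.

\begin{lemma}\label{lem:coupling}
For all $\eps\in\E$, we have $|p_\rho(\eps)-p^*(\eps)|=O(s^{-3})$.
\end{lemma}

\subsection{Strong Probes}

\begin{lemma}\label{lem:strong}
For either problem, and either kind of probe, $p^*$ is the acceptance probability of a $(2q+2)$-coin procedure.
\end{lemma}

\begin{proof}
The procedure generates the tree instance only as far as the local run needs it. To \emph{open} a block, it tosses the coin for the type, draws the orderings, and creates the links at all its slots. It opens the two blocks of the root link at the start. Before a probe to a seen vertex, it opens whichever of the one or two blocks of that vertex are not yet open.

The answer to the probe then depends only on open blocks and on names. A name is drawn when its vertex is first seen. In the matching case that vertex may lie in an unopened block. It is then the owner of the entry slot, and its name is uniform whatever the type turns out to be. At most $2q+2$ blocks are opened, and nothing but their types depends on $\eps$.
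\end{proof}

\subsection{Weak Probes}

\begin{lemma}\label{lem:weak}
Suppose that $\mathcal A$ is an LCA for MIS that makes weak probes, and that $q\ge s$. There is a $\lfloor3q/\sqrt s\rfloor$-coin procedure with $|P(\eps)-p^*(\eps)|\le e^{-\sqrt s/3}$ for all $\eps\in\E$.
\end{lemma}

\begin{proof}
Every vertex of the tree instance has degree $2d$, so degrees reveal nothing. Remote probes and repeated probes can be answered without looking at the instance, and we ignore them. Any other probe asks for one position in the ordering of one slot. We say that it is made \emph{in} the block of that slot.

Call a slot \emph{seen} if its link is seen. The blocks form a tree, so the first seen slot of a block is its entry slot, and every later one is discovered by a probe in that block. Number the seen slots of each block in order of discovery. The \emph{outcome} of a probe is either the number of a seen slot or the symbol \textsf{new}. The outcomes are all we need to carry out the local run. For a seen slot we return the name of its link. For \textsf{new} we create a link with a fresh uniform name, and an untouched block at its other end.

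The \emph{record} $R$ of a block is the sequence of probes made in it, each given by a slot number and a position, together with their outcomes. It includes the current probe, whose outcome is pending. Given the types, the entry slots and orderings of different blocks are independent. Hence, conditioned on all the types and on the history of the run, the outcome of the current probe has a distribution $\mu_\tau(\cdot\mid R)$ that depends only on the type $\tau$ and the record $R$ of its block. This distribution does not depend on $\eps$.

Let $\theta=1/\sqrt s$. We claim that if $t<\sqrt s$ earlier probes were made in the block, then
\begin{equation}\label{eq:new}
\mu_\tau(\textsf{new}\mid R)\ge1-\theta.
\end{equation}
To see this, condition further on the positions of the seen slots within the block. The requested entry is uniform among those slots adjacent to the probed slot that have not yet appeared in its ordering. There are at least $d-t\ge s$ of these, and at most $t$ of them are seen. This proves \eqref{eq:new}.

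The procedure postpones tossing the coin for the type of a block. It produces the outcome of a probe, made in a block with $t$ earlier probes, as follows.
\begin{enumerate}[noitemsep]
\item If the type $\tau$ has already been tossed, it samples from $\mu_\tau(\cdot\mid R)$.
\item Otherwise, if $t\ge\sqrt s$, it tosses $\tau$ and samples from $\mu_\tau(\cdot\mid R)$.
\item Otherwise, with probability $1-\theta$, it outputs \textsf{new} and tosses nothing. With probability $\theta$, it tosses $\tau$ and samples from
\[
\frac{\mu_\tau(\cdot\mid R)-(1-\theta)\mathbf 1_{\textsf{new}}}{\theta},
\]
which is a probability distribution by \eqref{eq:new}.
\end{enumerate}
Think of all the types as drawn in advance, with a toss merely revealing one of them. Conditioned on the types and on everything the procedure has done so far, the outcome has distribution $\mu_\tau(\cdot\mid R)$ in each of the three cases. So the procedure reproduces the local run exactly, and accepts with probability $p^*(\eps)$.

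It remains to count the coins. The second case occurs at most $q/\sqrt s$ times. The number of tosses in the third case is stochastically dominated by $B(q,\theta)$. By the Chernoff bound, it exceeds $2q\theta$ with probability at most $e^{-q\theta/3}\le e^{-\sqrt s/3}$. We let the procedure reject if it is about to toss more than $3q/\sqrt s$ coins.
\end{proof}

\subsection{The Lower Bounds}

\begin{theorem}\label{thm:main}
There are constants $c>0$ and $\Delta_0$ such that the following hold for all $\Delta\ge\Delta_0$ and $n\ge\Delta^{40}$, on graphs with $n$ vertices and maximum degree at most $\Delta$.
\begin{enumerate}
\item Every $q$-probe LCA for MIS that makes weak probes has $q\ge c\,\Delta^{5/2}/\log^3\Delta$.
\item Every $q$-probe LCA for MIS, or for maximal matching in bipartite graphs, has $q\ge c\,\Delta^{2}/\log^3\Delta$, even if it makes strong probes.
\end{enumerate}
Furthermore, both statements hold for tolerant LCAs.
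\end{theorem}

\begin{proof}
Every LCA is a tolerant LCA, so let $\mathcal A$ be tolerant. If $q>s^3$ there is nothing to prove. Since both bounds are superlinear in $s$, we may also increase $q$ so that $q\ge s$. Take the coin procedure of Lemma~\ref{lem:weak} for the first statement, and that of Lemma~\ref{lem:strong} for the second. By Lemmas~\ref{lem:seed} and~\ref{lem:coupling}, for every $\eps\in\E$,
\[
|bs\,P(\eps)-f(\eps)|\le17\delta+12s\bigl(O(s^{-3})+e^{-\sqrt s/3}\bigr)\le20\delta.
\]
Proposition~\ref{prop:corner} shows that the procedure needs $\Omega(s^2/\log^3s)$ coins. Its number of coins is at most $3q/\sqrt s$ in the first case and $2q+2$ in the second. As $s=\Theta(\Delta)$, the theorem follows.
\end{proof}

Taking $n=\Delta^{40}$ answers the question of \cite{Gha22}.

\begin{corollary}
There is no LCA for MIS with $\Delta^{a}\polylog n$ weak probes for any constant $a<5/2$. There is no LCA for MIS or for maximal matching with $\Delta^{a}\polylog n$ strong probes for any constant $a<2$.
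\end{corollary}

\section{Tightness with Respect to Strong Probes}
\label{sec:tight}

We show that the bound of Theorem~\ref{thm:main} for tolerant maximal matching cannot be improved by more than polylogarithmic factors. This is a direct consequence of known work.

Given an order on the edges, the greedy matching scans them in that order and takes each edge whose endpoints are both unmatched. Behnezhad \cite{Beh21} analyzes a recursive oracle that finds the edge of this matching at a given vertex, or reports that there is none. Each recursive call can be carried out with at most two strong probes.

\begin{fact}[\cite{Beh21}]\label{fact:beh}
In a graph with $m$ vertices and average degree $\bar d\ge1$, for a uniformly random order of the edges and an independent uniformly random vertex, the oracle makes $O(\bar d\log m)$ recursive calls in expectation.
\end{fact}

\begin{proposition}
There is a tolerant LCA for maximal matching that makes $O(\Delta^2\log n)$ strong probes.
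\end{proposition}

\begin{proof}
The seed specifies a uniformly random order on all pairs of names, and hence on the edges. On an inquiry $\{u,v\}$ with $u<v$, run the oracle at $u$ for at most $C\Delta^2\log n$ calls. Answer ``yes'' if it finishes and returns $\{u,v\}$.

Apply Fact~\ref{fact:beh} to the graph induced by the $m$ non-isolated vertices. By Markov's inequality, for a large enough constant $C$, the expected number of vertices at which the oracle does not finish is at most $m/(3\Delta)$. So with probability at least $2/3$ there are at most $m/\Delta$ of them. The only wrong answers are on edges of the greedy matching at these vertices, and each vertex has at most one such edge.
\end{proof}

For $\Delta\le n^{1/40}$, the strong-probe complexity of tolerant maximal matching is therefore $\Delta^2$, up to polylogarithmic factors in $n$. For weak probes we have no matching upper bound. Our stronger bound for MIS uses the fact that adjacency lists are unordered and that adjacency of a given pair cannot be tested directly. We leave open whether its exponent $5/2$ can be raised.

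\appendix

\section{Coupling a Core with the Tree Instance}
\label{app:coupling}

\begin{proof}[Proof of Lemma~\ref{lem:coupling}]
We expose the random bijection of the core as the local run proceeds. The inquired link joins a uniformly random left slot to a uniformly random right slot. Call a block \emph{met} once the link at one of its slots has been exposed. To \emph{open} a block, we expose the links at all its remaining slots, one at a time. We open the two blocks of the inquired link at the start. Before a probe to a seen vertex, we open the one or two blocks of that vertex. At most $2q+2$ blocks are opened, so after the first link there are at most $M=12s(2q+2)=O(s^4)$ exposures.

An exposure \emph{collides} if it leads to a block that has already been met. Each exposure picks a uniformly random unexposed slot on the other side, where at most $M+1$ blocks have been met and at most $M+1$ slots have been exposed. It therefore collides with probability at most
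\[
\frac{(M+1)bs}{bsN-(M+1)}\le\frac{2(M+1)}{N}.
\]
If it does not collide, it leads to a uniformly random slot of a new block. The types, the orderings and the names are independent of the bijection, so for this block they are distributed exactly as in the tree instance.

As long as there is no collision, the links of each open block lead to distinct blocks. Consequently none of these links is discarded in the matching core, and no entry is deleted from the list of a probed vertex in the MIS core. The two local runs can thus be coupled so that they receive the same answers until the first collision. The probability of a collision is at most $2M(M+1)/N=O(s^{-3})$.
\end{proof}

\end{document}
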